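\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Onsager universality for the spin correlations of aperiodic layered Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spontaneous magnetization of a layered Ising model on $\ZZ^2$ has critical exponent $1/8$ for every ergodic sequence of couplings with bounded fluctuations, as predicted by the Harris--Luck criterion. For Fibonacci, Thue--Morse and smooth Diophantine quasi-periodic couplings, among others, we obtain exact asymptotics for both the magnetization and the critical two-point function. The latter decays with exponent $1/4$ in every direction, and the two amplitudes are related by a universal constant. The modulation may be arbitrarily strong. The proof linearizes a recursion for ratios of minors near a spectral edge, following a method developed for log determinants of beta ensembles.
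\end{abstract}

\section{Introduction}
\subsection{Background}
The planar Ising model is the basic example of a phase transition with exactly known exponents. For constant couplings, the spontaneous magnetization vanishes at the critical point with exponent $1/8$, as found by Onsager and Yang \cite{Yang}. The critical spin correlation decays with exponent $1/4$, as found by Wu \cite{Wu}. Both computations rest on translation invariance.

One would like to know which inhomogeneities leave these exponents unchanged. McCoy and Wu \cite{MW68} introduced layered models, in which the couplings depend on one coordinate only. For independent random layers the transition is predicted to be of a different type (see also Fisher \cite{Fisher}). In 1993, Luck \cite{Luck} proposed a criterion for general sequences of layers, now called the Harris--Luck criterion. It predicts that the model stays in Onsager's universality class whenever the sums of consecutive couplings have bounded fluctuations, however strong the modulation is. Our purpose is to prove this prediction for the magnetization and the two-point function.

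\medskip\noindent\textbf{Layered Ising models:}
Let $(J_j,J_j')_{j\in\ZZ}$ take values in a compact subset of $(0,\infty)^2$. We consider spins $\sigma_{j,t}=\pm1$ on $\ZZ^2$ with formal Hamiltonian
\begin{equation}
-\sum_{j,t}\left(J_j\,\sigma_{j-1,t}\sigma_{j,t}+J_j'\,\sigma_{j,t}\sigma_{j,t+1}\right).
\end{equation}
We write $\av{\cdot}_\beta$ for the plus state at inverse temperature $\beta$, and $M_j(\beta)=\av{\sigma_{j,0}}_\beta$ for the spontaneous magnetization of column $j$. Set
\begin{equation}
x_j=\tanh(\beta J_j),\qquad y_j=e^{-2\beta J_j'},\qquad \ell_j(\beta)=\log(x_j/y_j).
\end{equation}
A homogeneous model is critical when $\ell_j=0$. Luck's condition of \emph{bounded fluctuations} reads as follows.
\begin{itemize}
\item[(A)] There are $\beta_c>0$ and a bounded sequence $(V_j)$ with $V_j-V_{j-1}=\ell_j(\beta_c)$ for all $j$.
\end{itemize}
With $x_j$ evaluated at $\beta_c$, define three positive sequences
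\begin{equation}\label{eq:pqd}
p_j=(x_j^{-2}-1)e^{-2V_{j-1}},\qquad q_j=(1-x_j^2)e^{2V_{j-1}},\qquad d_j=\ell_j'(\beta_c).
\end{equation}
Our second assumption says that the medium is homogeneous on average.
\begin{itemize}
\item[(B)] The sequences $p,q,d$ have Ces\`aro means $\bar p,\bar q,\bar d$, which are the same to the left and to the right.
\end{itemize}
By adding a constant to $V$ we arrange that $\bar p=\bar q=:\gamma$. The speed of averaging is measured by
\begin{equation}
D_j(n)=\max_{f\in\{p,q,d\}}\ \max_{0\le m\le n}\ \max\bigg\{\Big|\sum_{j<i\le j+m}(f_i-\bar f)\Big|,\ \Big|\sum_{j-m<i\le j}(f_i-\bar f)\Big|\bigg\}
\end{equation}
and by $D(n)=\sup_jD_j(n)$. Thus (B) says that $D_j(n)=o(n)$ for each $j$. The distance to criticality is measured by
\begin{equation}
\Delta=\bar d\,(\beta-\beta_c).
\end{equation}

\medskip\noindent\textbf{Motivation and related research:}
The standard example is the Fibonacci model, a layered quasicrystal. Tracy \cite{Tracy} showed that its specific heat diverges logarithmically, and Luck \cite{Luck} computed the amplitude of this divergence for many other sequences. For the associated quantum chains, the physics literature also contains exact computations of the boundary magnetization \cite{TIB} and of the scaling of the fermionic spectrum \cite{HGB}. Gallone and Mastropietro \cite{GM} proved Harris--Luck irrelevance for the specific heat and the energy correlations. Their modulation is weak and quasi-periodic, and it may depend on both coordinates.

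All of these quantities involve a bounded number of fermions. A bulk spin is a product of unboundedly many fermions, and its expectation is a determinant of growing size. Chelkak, Hongler and Mahfouf \cite{CHM} expressed the magnetization of the zig-zag layered model through the polar decomposition of a bidiagonal matrix. They pointed to the lack of asymptotic results for this formula in general, especially when the spectrum is singular continuous. That is the spectral type associated with Fibonacci sequences.

Spin correlations are known to be universal on isoradial graphs, by work of Chelkak, Izyurov and Mahfouf \cite{CIM}. Such graphs may be aperiodic, but their couplings obey exact integrability relations that a general layered model does not satisfy. The theory of s-embeddings \cite{Chelkak,Mahfouf} gives crossing estimates for much more general couplings. These yield polynomial bounds without identifying the exponents. To our knowledge, the exponents $1/8$ and $1/4$ have not previously been proved for the Fibonacci model, or for quasi-periodic layers even at weak modulation.

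\subsection{Main results}
We prove two theorems. The first concerns one spin, and the second concerns two.

\begin{theorem}[Spontaneous magnetization]\label{thm:one}
Assume (A) and (B).
\begin{enumerate}[(i)]
\item There are $C,\Delta_0>0$ such that, for all $j$ and $0<\Delta\le\Delta_0$,
\begin{equation}
\Big|\log M_j(\beta)-\frac18\log\Delta\Big|\le C\bigg(1+\sum_{n\le1/\Delta}\frac{D_j(n)}{n^2}\bigg).
\end{equation}
In particular, $M_j(\beta)=\Delta^{1/8+o(1)}$ as $\beta\downarrow\beta_c$, and $M_j(\beta)=0$ for $\beta\le\beta_c$.
\item If $\sum_nD_j(n)/n^2<\infty$, then the limit
\begin{equation}
\cA_j=\lim_{\beta\downarrow\beta_c}\Delta^{-1/8}M_j(\beta)
\end{equation}
exists in $(0,\infty)$. If $\sum_nD(n)/n^2<\infty$, the convergence is uniform in $j$, and the numbers $\cA_j$ are bounded away from $0$ and $\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Two-point function]\label{thm:two}
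Assume (A), (B) and $D(n)=o(n)$. Let $j,k,t$ vary in any way such that
\[
L:=\sqrt{(k-j)^2+(2t/\gamma)^2}\to\infty .
\]
\begin{enumerate}[(i)]
\item We have $\av{\sigma_{j,0}\sigma_{k,t}}_{\beta_c}=L^{-1/4+o(1)}$. If $\sum_nD(n)/n^2<\infty$, then
\begin{equation}
\av{\sigma_{j,0}\sigma_{k,t}}_{\beta_c}=\big(2^{-1/6}e^{3\zeta'(-1)}+o(1)\big)\,\cA_j\cA_k\,L^{-1/4}.
\end{equation}
\item If $L\Delta\to\tau\in(0,\infty)$ and $|k-j|/L\to\cos\psi$ with $\psi\in[0,\pi/2]$, then
\[
\frac{\av{\sigma_{j,0}\sigma_{k,t}}_\beta}{M_j(\beta)M_k(\beta)}
\]
converges to a limit that depends only on $(\tau,\psi)$, and not on the couplings.
\end{enumerate}
\end{theorem}

The limit in (ii) is therefore the scaling function of the homogeneous model, which Wu, McCoy, Tracy and Barouch \cite{WMTB} expressed through Painlev\'e III. The hypotheses hold in the standard examples.

\begin{corollary}\label{cor:ex}
\begin{enumerate}[(i)]
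\item If $(J_j,J_j')$ is stationary and ergodic and satisfies (A) almost surely, then almost surely $M_j(\beta)=(\beta-\beta_c)^{1/8+o(1)}$ for every $j$.
\item In each of the following cases, (A) and (B) hold and $D(n)=O(n^{1-c})$ for some $c>0$. Hence all conclusions of Theorems \ref{thm:one} and \ref{thm:two} apply.
\begin{enumerate}[(a)]
\item $(J_j,J_j')$ is a function of the $j$th letter of a two-sided fixed point of a primitive substitution whose non-leading eigenvalues have modulus less than one. This includes the Fibonacci and Thue--Morse sequences.
\item $(J_j,J_j')$ is a function of the $j$th letter of a Sturmian sequence with Diophantine slope.
\item $(J_j,J_j')$ is a $C^\infty$ function of $s_0+j\alpha$ on a torus, where $\alpha$ is Diophantine.
\end{enumerate}
\end{enumerate}
\end{corollary}

We do not treat unbounded fluctuations, or modulations that depend on both coordinates.

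Our method comes from the edge CLT for the log determinant of Laguerre beta ensembles, due to Collins-Woodfin and Le \cite{CWL}, which builds on work of Johnstone, Klochkov, Onatski and Pavlyshyn \cite{JKOP}. In \cite{CWL}, the ratio of consecutive minors of a shifted product $BB^T$ is compared with the root of an averaged recursion. The deviation obeys a nearly linear recursion, whose contraction is weak when the shift is close to the spectral edge. We apply this idea at the lower edge of a matrix $BB^T$ built from the couplings. There is no independence in our setting, so summation by parts replaces the concentration inequalities. A related link between averaging and Weyl functions appears in \cite{ELS}.

The magnetization is not itself a ratio of characteristic polynomials. The new ingredient is Proposition \ref{prop:stab}, which shows that its logarithm is a Lipschitz functional of two such ratios. This lets us compare the layered model directly with a homogeneous one.

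\subsection{Organization of this paper}
Section \ref{sec:setup} introduces the matrix $B$, two functions $a_j,b_j$ attached to it, and their recursions. Section \ref{sec:formula} expresses the magnetization through $a_j,b_j$ and proves the Lipschitz estimate. Section \ref{sec:linear} linearizes the recursions. Theorem \ref{thm:one} is proved in Section \ref{sec:one} and Theorem \ref{thm:two} in Section \ref{sec:two}. The Appendix contains the transfer matrix computation, a continuity lemma and the proof of Corollary \ref{cor:ex}.

\section{Set-up and preliminary lemmas}\label{sec:setup}
\subsection{Remarks on notation}
Unless stated otherwise, the positive constants $C,c$ depend only on the range of the couplings, on $\beta_c$ and on $\sup|V_j|$. We write $f\asymp g$ when $cg\le f\le Cg$. We always take $\delta:=\beta-\beta_c\in[0,\delta_0]$, with $\delta_0$ a small constant. Note that $\Delta\asymp\delta$ and $p_i,q_i,d_i\asymp1$. The function $D_j$ is nondecreasing and satisfies $D_j(n)\le Cn$. The transpose involves no complex conjugation, and $\|\cdot\|_1$ is the trace norm.

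\subsection{Set-up}
Fix integers $j_-<j_+$. Let $\av{\cdot}_S$ be the Gibbs measure on the strip $S=\{j_-<j<j_+\}\times\ZZ$, with plus spins on the columns $j_\pm$. For a column $j$ of the strip, put
\[
m_j=\av{\sigma_{j,0}}_S,\qquad n^-=j-j_-,\qquad n^+=j_+-j .
\]
As $j_\pm\to\pm\infty$, the measure $\av{\cdot}_S$ converges to the plus state.

Our matrices are indexed by $I=\{j_-+1,\dots,j_+\}$. Let $X=\diag(x_i)$ and $\rho=\diag(\rho_i)$, where $\rho_i=(1-x_i^2)^{1/2}$. Let $Y$ have entries $Y_{i+1,i}=y_i$ and zeros elsewhere. Define
\begin{equation}\label{eq:B}
B=\rho^{-1}(X-Y)(1-XY)^{-1}\rho=X-\rho\,Y(1-XY)^{-1}\rho .
\end{equation}
This matrix is lower triangular, with
\[
B_{ll}=x_l,\qquad B_{kl}=-\rho_k\rho_l\,y_l\prod_{l<i<k}x_iy_i\quad(k>l).
\]
Its principal block on a subinterval of $I$ is the matrix \eqref{eq:B} of that subinterval. We denote such blocks by $B_{\le j}$, $B_{>j}$, and so on. We also set
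\[
U=B(B^TB)^{-1/2},\qquad \cH(\e)=\begin{pmatrix}\e&B\\-B^T&\e\end{pmatrix},\qquad \chi(\e)=\frac{1+\ii\e}{1-\ii\e}.
\]
The next lemma is a form of the free fermion solution \cite{SML}. Part (i) is the analog for straight layers of the formula in \cite{CHM}. We prove it in the Appendix.

\begin{lemma}\label{lem:fermion}
The singular values of $B$ lie in $(0,1)$. Let $j_-<j\le k<j_+$, and let the subscripts $-$ and $+$ refer to the index sets $\{i\le j\}$ and $\{i>k\}$.
\begin{enumerate}[(i)]
\item We have $m_j=\det U_{--}$ and $m_k=\det U_{++}$.
\item For every integer $t\ge0$,
\[
\av{\sigma_{j,0}\sigma_{k,t}}_S^2=\det\begin{pmatrix}P_-&Q\\-Q^T&P_+\end{pmatrix},
\]
where
\[
P_\pm=\begin{pmatrix}0&U_{\pm\pm}\\-U_{\pm\pm}^T&0\end{pmatrix},\qquad Q=-\frac1\pi\oint\chi(\e)^t\,[\cH(\e)^{-1}]_{-+}\,d\e .
\]
The restriction $[\,\cdot\,]_{-+}$ is taken in each of the four blocks. The contour runs counterclockwise around the poles in the upper half-plane, and around no others.
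\end{enumerate}
\end{lemma}

The block of $B$ with rows $k>j$ and columns $l\le j$ has rank one. It equals $-u^{(j)}(v^{(j)})^T$, where
\begin{equation}
u^{(j)}_k=e^{-V_j}\rho_k\prod_{j<i<k}x_iy_i,\qquad v^{(j)}_l=e^{V_j}\rho_l\,y_l\prod_{l<i\le j}x_iy_i .
\end{equation}
Both vectors have norm at most $C$. Our main objects are the functions
\begin{equation}\label{eq:ab}
\begin{split}
a_j(\e)&=\e\,(v^{(j)})^T\big(B_{\le j}^TB_{\le j}+\e^2\big)^{-1}v^{(j)},\\
b_j(\e)&=\e\,(u^{(j)})^Tz^{(j)},\qquad z^{(j)}=\big(B_{>j}B_{>j}^T+\e^2\big)^{-1}u^{(j)},
\end{split}
\end{equation}
with $a_{j_-}=b_{j_+}=0$.

The proof of Theorem \ref{thm:one} has three steps.
\begin{enumerate}
\item We write $\log m_j=\cF(a_j,b_j)$, where the functional $\cF$ does not depend on the couplings. We show that $\cF$ is Lipschitz in $L^1(d\e/\e)$ on bounded functions.
\item We linearize the recursions for $a_j$ and $b_j$. For small $\e$ and $\delta$, both are close to an explicit function that depends on the couplings only through $\gamma$ and $\Delta$.
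\item We compare with the homogeneous model that has the same $\gamma$ and $\Delta$.
\end{enumerate}

\subsection{The recursions for $a_j$ and $b_j$}
Let $\tilde p_i,\tilde q_i$ be given by \eqref{eq:pqd} with $x_i$ evaluated at $\beta$, and let $\eta_i=\ell_i(\beta)-\ell_i(\beta_c)$. Then
\begin{equation}\label{eq:taylor}
\tilde p_i=p_i+O(\delta),\qquad \tilde q_i=q_i+O(\delta),\qquad \eta_i=\delta d_i+O(\delta^2)\ge c\delta .
\end{equation}

\begin{lemma}\label{lem:rec}
For $i\in I$,
\begin{align}
b_{i-1}&=\frac{\e\tilde p_i+(1+\e^2x_i^2)e^{-2\eta_i}b_i}{1+\e^2x_i^{-2}+\e\tilde q_ie^{-2\eta_i}b_i},\label{eq:recb}\\
a_i&=e^{-2\eta_i}\,\frac{\e\tilde q_i+(1+\e^2x_i^2)a_{i-1}}{1+\e^2x_i^{-2}+\e\tilde p_ia_{i-1}}.\label{eq:reca}
\end{align}
Moreover, the restriction of $z^{(i-1)}$ to the indices larger than $i$ equals $\theta_iz^{(i)}$, where
\begin{equation}\label{eq:theta}
\theta_i=\frac{e^{-\eta_i}(1+\e^2)}{1+\e^2x_i^{-2}+\e\tilde q_ie^{-2\eta_i}b_i}.
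\end{equation}
\end{lemma}

\begin{proof}
For a real matrix $A$, a vector $u$ and $\e>0$,
\[
u^T(AA^T+\e^2)^{-1}u=\min\{|f|^2+|h|^2:\ Af+\e h=u\},
\]
and the minimizer has $h=\e(AA^T+\e^2)^{-1}u$. Write $x=x_i$ and
\[
\varpi=y_ie^{V_i}=x\,e^{V_{i-1}-\eta_i}.
\]
Take $A=B_{\ge i}$, whose first column is $(x,-\rho_i\varpi u^{(i)})$, and $u=e^{V_{i-1}}u^{(i-1)}=(\rho_i,\,x\varpi u^{(i)})$.

If the first coordinate of $f$ is $s$, then that of $h$ is $(\rho_i-xs)/\e$. The remaining coordinates satisfy $B_{>i}f'+\e h'=(x+\rho_is)\varpi u^{(i)}$. With $w=\varpi^2b_i$, this gives
\[
e^{2V_{i-1}}b_{i-1}=\min_s\Big\{\e s^2+\frac{(\rho_i-xs)^2}{\e}+w(x+\rho_is)^2\Big\}=\frac{\e\rho_i^2+(1+\e^2x^2)w}{x^2+\e^2+\e\rho_i^2w}.
\]
At the minimum, $x+\rho_is=x(1+\e^2)/(x^2+\e^2+\e\rho_i^2w)$. These two identities are \eqref{eq:recb} and \eqref{eq:theta}.

The same computation applies to $B_{\le i}^T$ with the order of the indices reversed. It shows that $\varpi^{-2}a_i$ equals the displayed fraction at $w=e^{-2V_{i-1}}a_{i-1}$, which is \eqref{eq:reca}.
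\end{proof}

By a Schur complement, $x_i^2$ times the denominator in \eqref{eq:recb} equals
\[
\det(B_{\ge i}B_{\ge i}^T+\e^2)\big/\det(B_{>i}B_{>i}^T+\e^2).
\]
So \eqref{eq:recb} is the counterpart of the recursion for ratios of minors in \cite{CWL}, and $\e\to0$ is the approach to the edge.

\subsection{Known results and the reference model}\label{sec:known}
We use two facts about the homogeneous model, in which $x_j=x$ and $y_j=y$. For $x>y$, the Onsager--Yang formula (see \cite{Yang,MWbook} and \cite[Section 3]{CHM}) states that
\begin{equation}\label{eq:OY}
M^8=1-\bigg(\frac{y(1-x^2)}{x(1-y^2)}\bigg)^2 .
\end{equation}
For $x=y$, as $r^2+t^2\to\infty$,
\begin{equation}\label{eq:Wu}
\av{\sigma_{0,0}\sigma_{r,t}}\sim2^{1/12}e^{3\zeta'(-1)}\Big(\frac{1+x^2}{1-x^2}\Big)^{1/4}\Big(r^2+\frac{4x^2t^2}{(1-x^2)^2}\Big)^{-1/8}.
\end{equation}
This is due to Wu \cite{Wu} along a row. In general it is the rectangular lattice case of \cite{CIM}.

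Let $x_\circ\in(0,1)$ solve $(1-x_\circ^2)/x_\circ=\gamma$. The \emph{reference model} is the homogeneous model with $x=y=x_\circ$ at $\beta_c$, and we mark its quantities with $\circ$. With $e^{2V^\circ}=1/x_\circ$, it satisfies (A) and (B) with $p^\circ=q^\circ=\gamma$ and $D^\circ=0$. We always take it at the inverse temperature $\beta_c+\Delta/d^\circ$, so that the two models share both $\gamma$ and $\Delta$. Formulas \eqref{eq:OY} and \eqref{eq:Wu} become
\begin{equation}\label{eq:ref}
M^\circ\sim\cA^\circ\Delta^{1/8},\qquad \av{\sigma_{j,0}\sigma_{k,t}}^\circ_{\beta_c}\sim2^{-1/6}e^{3\zeta'(-1)}(\cA^\circ)^2L^{-1/4},
\end{equation}
where $(\cA^\circ)^8=2(1+x_\circ^2)/(1-x_\circ^2)$.

We also use two correlation inequalities. For a ferromagnet in nonnegative fields, spin correlations increase with the couplings and the fields (Griffiths), while truncated two-point functions decrease with the fields \cite{GHS}. The strip measure arises from the plus state by applying infinite fields outside $S$. Hence
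\begin{equation}\label{eq:GHS}
\av{\sigma_{j,0}\sigma_{k,t}}_S-m_jm_k\le\av{\sigma_{j,0}\sigma_{k,t}}_\beta\le\av{\sigma_{j,0}\sigma_{k,t}}_S .
\end{equation}
This way of removing a boundary is also used in \cite{CHI}.

\section{Expressing $\log m_j$ in terms of $a_j$ and $b_j$}\label{sec:formula}
Let $\cS$ be the convex set of functions
\[
a(\e)=\int\frac{\e}{\lambda^2+\e^2}\,\mu(d\lambda),
\]
where $\mu$ is a nonzero positive measure with finite support in $(0,\infty)$. Each $a\in\cS$ is bounded on $(0,\infty)$ and determines $\mu$. For $j_-<j<j_+$, the functions \eqref{eq:ab} belong to $\cS$.

Given $a,b\in\cS$, choose a positive definite matrix $\Lambda$ and a vector $v$ with $a(\e)=\e v^T(\Lambda^2+\e^2)^{-1}v$. Define
\begin{equation}\label{eq:K}
g_\e=\Lambda^{1/2}(\Lambda^2+\e^2)^{-1}v,\qquad K=\frac2\pi\int_0^\infty\frac{\e\,b(\e)}{1+a(\e)b(\e)}\,g_\e g_\e^T\,d\e .
\end{equation}

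\begin{lemma}\label{lem:K}
If $a,b\le C_0$ on $(0,\infty)$, then $0\le K\le C_0^2/(1+C_0^2)$. Moreover, $|g_\e|^2\le a(\e)/(2\e^2)$ for $\e>0$.
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives $g_\e g_\e^T\le\e^{-1}a(\e)\Lambda(\Lambda^2+\e^2)^{-1}$. The first claim follows because $\frac2\pi\int_0^\infty\Lambda(\Lambda^2+\e^2)^{-1}d\e=1$. The second follows from $\lambda/(\lambda^2+\e^2)\le1/(2\e)$.
\end{proof}

We may therefore set
\begin{equation}
\cF(a,b)=\log\det(1-K),\qquad H(\e,\e')=g_\e^T(1-K)^{-1}g_{\e'} .
\end{equation}
Neither depends on the choice of $(\Lambda,v)$. Indeed, the cyclic subspace of $v$ is a copy of $L^2(\mu)$ that contains every $g_\e$, and $K$ vanishes on its orthogonal complement.

\begin{lemma}\label{lem:formula}
Let $B=\begin{pmatrix}B_-&0\\-uv^T&B_+\end{pmatrix}$ be any real matrix with $\det B_\pm>0$ and $u,v\ne0$. Define $U$ and $\cH$ from $B$ as before. Put $\Lambda=(B_-^TB_-)^{1/2}$ and
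\[
w=(\Lambda^2+\e^2)^{-1}v,\qquad z=(B_+B_+^T+\e^2)^{-1}u,\qquad a=\e v^Tw,\qquad b=\e u^Tz .
\]
Then
\begin{gather}
U_{--}=B_-\Lambda^{-1/2}(1-K)\Lambda^{-1/2},\label{eq:Umm}\\
[\cH^{-1}]_{-+}=\frac1{1+ab}\begin{pmatrix}B_-w\\-\e w\end{pmatrix}\begin{pmatrix}\e z\\-B_+^Tz\end{pmatrix}^{T}.\label{eq:Hmp}
\end{gather}
Consequently, $\log m_j=\cF(a_j,b_j)$, and $\cF(a,b)=\cF(b,a)$ for all $a,b\in\cS$.
\end{lemma}

\begin{proof}
Let $G=(B^TB+\e^2)^{-1}$. We have $|u|^2-u^TB_+(B_+^TB_++\e^2)^{-1}B_+^Tu=\e b$, so block inversion gives
\[
G_{--}=(\Lambda^2+\e^2+\e b\,vv^T)^{-1}=(\Lambda^2+\e^2)^{-1}-\frac{\e b}{1+ab}\,ww^T,\qquad G_{-+}=\frac{wz^TB_+}{1+ab}.
\]
Since $U=\frac2\pi\int_0^\infty BG\,d\e$ and $(BG)_{--}=B_-G_{--}$, we obtain \eqref{eq:Umm}. Next,
\[
(GB^T)_{-+}=-G_{--}vu^T+G_{-+}B_+^T=-\frac{\e^2\,wz^T}{1+ab}.
\]
Inserting these expressions into
\[
\cH^{-1}=\begin{pmatrix}\e^{-1}(1-BGB^T)&-BG\\GB^T&\e G\end{pmatrix}
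\]
yields \eqref{eq:Hmp}.

As $\det B_-=\det\Lambda$, identity \eqref{eq:Umm} gives $\log\det U_{--}=\cF(a,b)$. With Lemma \ref{lem:fermion}, this proves $\log m_j=\cF(a_j,b_j)$.

The matrix $B^T$, with its two blocks exchanged, has the same form and has polar factor $U^T$. Thus $\log\det U_{++}=\cF(b,a)$. Since $U$ is orthogonal with determinant one, its complementary principal minors are equal. Finally, every pair in $\cS$ arises from diagonal matrices $B_\pm$. This proves the symmetry.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $a,b,\tilde a,\tilde b\in\cS$ be bounded by $C_0$. Put $b_s=b+s(\tilde b-b)$, and let $H_s$ be the kernel $H$ of the pair $(a,b_s)$. Then
\begin{equation}\label{eq:diff}
\cF(a,\tilde b)-\cF(a,b)=-\int_0^1\!\!\int_0^\infty h_s(\e)\,\big(\tilde b(\e)-b(\e)\big)\frac{d\e}{\e}\,ds,
\end{equation}
where
\[
0\le h_s(\e):=\frac2\pi\,\frac{\e^2H_s(\e,\e)}{(1+a(\e)b_s(\e))^2}\le\frac{1+C_0^2}{\pi}\,a(\e).
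\]
Furthermore,
\begin{equation}\label{eq:stab}
|\cF(a,b)-\cF(\tilde a,\tilde b)|\le\frac{1+C_0^2}\pi\int_0^\infty\big(a\,|b-\tilde b|+\tilde b\,|a-\tilde a|\big)\frac{d\e}\e .
\end{equation}
\end{proposition}

\begin{proof}
The vectors $g_\e$ depend only on $a$. So the matrix $K_s$ of the pair $(a,b_s)$ satisfies
\[
\partial_sK_s=\frac2\pi\int_0^\infty\frac{\e(\tilde b-b)}{(1+ab_s)^2}\,g_\e g_\e^T\,d\e .
\]
Identity \eqref{eq:diff} follows from $\partial_s\log\det(1-K_s)=-\Tr[(1-K_s)^{-1}\partial_sK_s]$. Lemma \ref{lem:K} gives $\|(1-K_s)^{-1}\|\le1+C_0^2$, and hence the bound on $h_s$. By symmetry,
\begin{equation}\label{eq:split}
\cF(\tilde a,\tilde b)-\cF(a,b)=\big[\cF(a,\tilde b)-\cF(a,b)\big]+\big[\cF(\tilde b,\tilde a)-\cF(\tilde b,a)\big].
\end{equation}
Applying \eqref{eq:diff} to both brackets proves \eqref{eq:stab}.
\end{proof}

To obtain limits as well as bounds, we need the following lemma. Its proof is in the Appendix.

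\begin{lemma}\label{lem:cont}
Suppose that a sequence of pairs $(a,b)$ in $\cS$ is uniformly bounded and converges pointwise on $(0,\infty)$. Let $\e,\e'$ be nonzero complex numbers whose squares have nonnegative real part. Then $H(\e,\e')$ converges, and its limit depends only on $\e,\e'$ and the limiting pair.
\end{lemma}

\section{Linear approximation for $a_j$ and $b_j$}\label{sec:linear}
Expanding \eqref{eq:recb} to first order and averaging its coefficients leads to the equation
\begin{equation}\label{eq:ode}
\varphi'=\gamma\e(1-\varphi^2)-2\Delta\varphi,\qquad\varphi(0)=0 .
\end{equation}
Its solution is
\begin{equation}\label{eq:phi}
\varphi(n)=\frac{\gamma\e}{\Delta+\sqrt{\gamma^2\e^2+\Delta^2}\,\coth\big(n\sqrt{\gamma^2\e^2+\Delta^2}\big)} .
\end{equation}
This function is increasing in $n$. Writing $\kappa=\e+\delta+1/n$, we have
\begin{equation}\label{eq:phibd}
\varphi(n)\asymp\frac\e\kappa,\qquad0\le1-\varphi(n)\le C\,\frac{\delta+1/n}{\kappa}.
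\end{equation}

\begin{proposition}\label{prop:lin}
Let $n=n^+$ and $\kappa=\e+\delta+1/n$. There is a constant $\e_0>0$ such that
\begin{enumerate}[(i)]
\item $b_j(\e)\le C\min(\e/\kappa,\,1/\e)$ for all $\e>0$;
\item for $0<\e\le\e_0$,
\[
|b_j(\e)-\varphi(n)|\le C\e\Big(1+\kappa\sum_{i\ge1}e^{-c\kappa i}D_j(i)\Big).
\]
\end{enumerate}
The same statements hold for $a_j$, with $n=n^-$.
\end{proposition}

\begin{proof}
(i) The bound $C/\e$ follows from $|u^{(j)}|\le C$. The right side of \eqref{eq:recb} is increasing in $b_i$, because
\[
(1+\e^2x_i^2)(1+\e^2x_i^{-2})-\e^2\tilde p_i\tilde q_i=(1+\e^2)^2>0 .
\]
It maps $[0,C_0]$ into itself as soon as $C_0^2\ge\sup_i\tilde p_i/\tilde q_i$. Thus $b_i\le C_0$ for all $i$. Also $b_{i-1}\le C\e+e^{-c\delta}b_i$, and therefore $b_j\le C\e\min(n,1/\delta)$. These bounds prove (i).

(ii) Take $j=0$. By (i) we have $b_i\le C$ and $\delta b_i\le C\e$. Hence \eqref{eq:taylor} and \eqref{eq:recb} give
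\begin{equation}\label{eq:exp}
b_{i-1}=b_i+\e p_i-2\delta d_ib_i-\e q_ib_i^2+O(\e\kappa).
\end{equation}
Put $\varphi_i=\varphi(n-i)$. From \eqref{eq:ode} we have $0\le\varphi'\le\gamma\e$ and $|\varphi''|\le C\e\kappa$, so
\[
\varphi_{i-1}=\varphi_i+\e\gamma-2\delta\bar d\varphi_i-\e\gamma\varphi_i^2+O(\e\kappa).
\]
The deviation $R_i=b_i-\varphi_i$ therefore satisfies $R_n=0$ and
\begin{equation}\label{eq:R}
R_{i-1}=\xi_i+\omega_iR_i+O(\e\kappa),
\end{equation}
where
\begin{align*}
\xi_i&=\e(p_i-\gamma)-2\delta\varphi_i(d_i-\bar d)-\e\varphi_i^2(q_i-\gamma),\\
\omega_i&=1-2\delta d_i-\e q_i(b_i+\varphi_i).
\end{align*}
We have absorbed the quadratic term into $\omega_i$. This is harmless because $b_i\ge0$. For small $\e_0$ and $\delta_0$, all $\omega_i$ lie in $[\frac12,1]$. With $\pi_i=\omega_1\cdots\omega_{i-1}$, iterating \eqref{eq:R} gives
\begin{equation}\label{eq:R0}
R_0=\sum_{i=1}^n\pi_i\big(\xi_i+O(\e\kappa)\big).
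\end{equation}

For $i\le n/2$, \eqref{eq:phibd} gives $\varphi_i\ge c\e/\kappa$, and so
\[
1-\omega_i\ge c(\delta+\e^2/\kappa)\ge c(\kappa/4-1/n).
\]
Keeping only the first half of the factors in $\pi_i$, we get $\pi_i\le Ce^{-c\kappa i}$ for all $i\le n$. The error terms in \eqref{eq:R0} thus contribute $O(\e)$.

The three sequences $\e\pi_i$, $\delta\varphi_i\pi_i$ and $\e\varphi_i^2\pi_i$ are nonnegative, nonincreasing and bounded by $C\e e^{-c\kappa i}$. Let $(w_i)$ be one of them, with $w_{n+1}=0$, and let $f\in\{p,q,d\}$. Summation by parts gives
\begin{align*}
\Big|\sum_{i=1}^nw_i(f_i-\bar f)\Big|&\le\sum_{i=1}^n(w_i-w_{i+1})D_0(i)=\sum_{i=1}^nw_i\big(D_0(i)-D_0(i-1)\big)\\
&\le C\e\sum_{i\ge1}e^{-c\kappa i}\big(D_0(i)-D_0(i-1)\big)\le C\e\kappa\sum_{i\ge1}e^{-c\kappa i}D_0(i).
\end{align*}
This proves (ii).

For $a_j$, recursion \eqref{eq:reca} gives the same a priori bounds and the expansion
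\[
a_i=a_{i-1}+\e q_i-2\delta d_ia_{i-1}-\e p_ia_{i-1}^2+O(\e\kappa).
\]
This is \eqref{eq:exp} with the direction reversed and with $p,q$ exchanged. Since $\bar p=\bar q$, the same proof applies.
\end{proof}

Consider a sequence of columns $j$. We say that \emph{the environment converges} along it if $(J_{j+i},J'_{j+i},V_{j+i})$ converges for every fixed $i$. By compactness, this holds along a subsequence of any sequence.

\begin{lemma}\label{lem:fixed}
Suppose that $\delta\to0$, $n^\pm\to\infty$ and the environment converges. Then, for each fixed $\e>0$, both $a_j(\e)$ and $b_j(\e)$ converge. The limits depend only on $\e$ and the limiting environment.
\end{lemma}

\begin{proof}
For fixed $\e$, the coefficients of the M\"obius maps \eqref{eq:recb} and \eqref{eq:reca} lie in a compact subset of $(0,\infty)$. These maps send $[0,\infty]$ into a fixed compact subset of $(0,\infty)$, and they uniformly contract the metric $|\log z-\log z'|$. So $a_j$ and $b_j$ are determined by the $m$ nearest maps, up to an error exponentially small in $m$. Each of these maps converges.
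\end{proof}

\section{Asymptotics of the magnetization (Theorem \ref{thm:one})}\label{sec:one}
Throughout this section we assume $n\le n^\pm\le2n$, and we set $\nu=\delta+1/n$ and $\kappa=\e+\nu$. We write $m_j^\circ$ for the magnetization of the reference model in the same strip.

\begin{proposition}\label{prop:comp}
\begin{enumerate}[(i)]
\item We have
\[
\big|\log(m_j/m_j^\circ)\big|\le C\Big(1+\sum_{i\le1/\nu}D_j(i)/i^2\Big).
\]
\item Consider a sequence along which $\nu\to0$ and the environment converges. Suppose that $D_j\le D^*$ along it, where $\sum_iD^*(i)/i^2<\infty$. Then $\log(m_j/m_j^\circ)$ converges, and the limit depends only on the limiting environment.
\end{enumerate}
\end{proposition}

\begin{proof}
Proposition \ref{prop:lin} applies to both models, with the same function $\varphi$. It shows that $a_j,b_j,a_j^\circ,b_j^\circ$ are bounded by a constant, and that
\begin{equation}\label{eq:dom}
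\frac{a_j|b_j-b_j^\circ|+b_j^\circ|a_j-a_j^\circ|}{\e}\le
\begin{cases}
C+C\e\sum_{i\ge1}e^{-c(\e+\nu)i}D_j(i),&\e\le\e_0,\\[2pt]
C\e^{-3},&\e>\e_0 .
\end{cases}
\end{equation}
The integral of the right side is at most $C+C\sum_ie^{-c\nu i}D_j(i)/i^2$. The terms with $i>1/\nu$ contribute $O(1)$, since $D_j(i)\le Ci$. Now (i) follows from Lemma \ref{lem:formula} and \eqref{eq:stab}.

For (ii), use \eqref{eq:split} to write $\log(m_j^\circ/m_j)$ as a sum of two integrals of the form \eqref{eq:diff}. By Lemmas \ref{lem:fixed} and \ref{lem:cont}, the integrands converge pointwise, and their limits depend only on the limiting environment. They are dominated by a multiple of the right side of \eqref{eq:dom}, with $\nu$ replaced by $0$ and $D_j$ by $D^*$. That function is integrable, so dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Fix $\delta>0$ and let $n\to\infty$ in Proposition \ref{prop:comp}(i). Together with \eqref{eq:ref}, this gives the inequality in (i). Changing the range of summation from $1/\delta$ to $1/\Delta$ costs only $O(1)$. By (B), the sum is $o(\log(1/\Delta))$. Hence $M_j=\Delta^{1/8+o(1)}$, and monotonicity in $\beta$ gives $M_j=0$ for $\beta\le\beta_c$.

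For (ii), fix $j$ and let $\delta\downarrow0$ along any sequence. Choose $n$ so large that $m_j/M_j\to1$ and $m_j^\circ/M^\circ\to1$. By Proposition \ref{prop:comp}(ii) with $D^*=D_j$, the ratio $M_j/M^\circ$ converges to a positive limit that does not depend on the sequence. By \eqref{eq:ref}, $\cA_j$ exists, and this limit equals $\cA_j/\cA^\circ$.

Now assume $\sum_iD(i)/i^2<\infty$. The bounds on $\cA_j$ follow from (i). We claim that
\begin{equation}\label{eq:unif}
\frac{m_j}{m_j^\circ}=(1+o(1))\frac{\cA_j}{\cA^\circ}\qquad\text{as }\nu\to0,\text{ uniformly in }j .
\end{equation}
It suffices to check this along sequences of columns for which the environment converges. Along such a sequence, the limit in Proposition \ref{prop:comp}(ii) does not depend on how $\delta$ and the strips are chosen. By the previous paragraph, we can choose them, for each column in turn, so that $\log(m_j/m_j^\circ)-\log(\cA_j/\cA^\circ)\to0$. The same then holds for every choice, which proves \eqref{eq:unif}. Letting $n\to\infty$ in \eqref{eq:unif} gives the uniform convergence in (ii).
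\end{proof}

Note that \eqref{eq:unif} includes the case $\delta=0$. We need one more bound in that case.

\begin{lemma}\label{lem:strip}
If $\delta=0$ and $n$ is large, then $m_j^\circ\asymp n^{-1/8}$.
\end{lemma}

\begin{proof}
We compare with the reference model at $\Delta=1/n$, in a strip of half-width $n'\ge n$ centered at $j$. In both settings $\kappa\asymp\e+1/n$. Since $D^\circ=0$, Proposition \ref{prop:lin} and \eqref{eq:phibd} show that all four functions are at most $C\min(\e/\kappa,1/\e)$. For $\e\le\e_0$, they are also within $C\e+C/(n\kappa)$ of $1$. By \eqref{eq:stab}, the logarithms of the two magnetizations differ by at most
\[
C+C\int_0^{\e_0}\frac1\kappa\Big(\e+\frac1{n\kappa}\Big)d\e\le C .
\]
Let $n'\to\infty$ and apply \eqref{eq:ref}.
\end{proof}

\section{Extension to two spins (Theorem \ref{thm:two})}\label{sec:two}
\subsection{Set-up}
By symmetry we may assume that $r:=k-j\ge0$ and $t\ge0$. We use the strip with $j_-=j-n$ and $j_+=k+n$, where $n\ge L$. Both columns then satisfy the standing assumption of Section \ref{sec:one}. Theorem \ref{thm:two} reduces to the following statement.

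\begin{proposition}\label{prop:ratio}
Assume $D(i)=o(i)$. Suppose that $L\to\infty$ and
\[
L\Delta\to\tau\in[0,\infty),\qquad n/L\to N\in[1,\infty],\qquad r/L\to\cos\psi,
\]
where $\tau+1/N>0$ and $\psi\in[0,\pi/2]$. Then $\av{\sigma_{j,0}\sigma_{k,t}}_S/(m_jm_k)$ converges to a finite limit $F(\tau,N,\psi)$ that does not depend on the couplings.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:two}]
For (ii), take $N=\infty$, with $n$ so large that the ratio in the strip differs from the ratio in the plane by $o(1)$.

For (i), pass to a subsequence along which $r/L$ converges. Take $\delta=0$ and $n=\lceil NL\rceil$ with $N$ fixed. Let $\Gamma$ and $\Gamma^\circ$ be the critical correlations of the two models in the plane. By \eqref{eq:GHS} and Proposition \ref{prop:ratio}, both $\Gamma/(m_jm_k)$ and $\Gamma^\circ/(m_j^\circ m_k^\circ)$ lie in the interval
\[
\big[F(0,N,\psi)-1-o(1),\ F(0,N,\psi)+o(1)\big].
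\]
By \eqref{eq:ref} and Lemma \ref{lem:strip}, the second ratio is at least $cN^{1/4}$, with $c$ independent of $N$. Thus $F(0,N,\psi)\ge cN^{1/4}$, and for large $N$,
\[
\limsup_{L\to\infty}\Big|\log\frac{\Gamma}{\Gamma^\circ}-\log\frac{m_jm_k}{m_j^\circ m_k^\circ}\Big|\le CN^{-1/4}.
\]
The second logarithm is $o(\log L)$ by Proposition \ref{prop:comp}(i), which gives the exponent. If $\sum_iD(i)/i^2<\infty$, it equals $\log(\cA_j\cA_k/(\cA^\circ)^2)+o(1)$ by \eqref{eq:unif}. We conclude by letting $N\to\infty$ and using \eqref{eq:ref}.
\end{proof}

\subsection{A determinant for the ratio}
Let $\Lambda_-=(B_{\le j}^TB_{\le j})^{1/2}$ and $\Lambda_+=(B_{>k}B_{>k}^T)^{1/2}$. Let $g^-,K_-,H_-$ be the objects of Section \ref{sec:formula} for the pair $(a_j,b_j)$, built from $(\Lambda_-,v^{(j)})$. Let $g^+,K_+,H_+$ be those for the pair $(b_k,a_k)$, built from $(\Lambda_+,u^{(k)})$. Define
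\begin{gather*}
\Theta(\e)=\frac{\theta_{j+1}\cdots\theta_k}{1+a_jb_j},\qquad\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\\
W=\frac1\pi\oint\chi(\e)^t\,\Theta(\e)\left[\binom1{-\e}\otimes g^-_\e\right]\left[\binom{\e}{-1}\otimes g^+_\e\right]^Td\e .
\end{gather*}

\begin{lemma}\label{lem:det}
We have $\av{\sigma_{j,0}\sigma_{k,t}}_S^2=m_j^2m_k^2\det(1+\cZ)$, where
\[
\cZ=\big[\Omega\otimes(1-K_-)^{-1}\big]\,W\,\big[\Omega\otimes(1-K_+)^{-1}\big]\,W^T .
\]
\end{lemma}

\begin{proof}
Put $E_-=\diag(B_{\le j}\Lambda_-^{-1/2},\Lambda_-^{-1/2})$ and $E_+=\diag(\Lambda_+^{-1/2},B_{>k}^T\Lambda_+^{-1/2})$. Apply \eqref{eq:Umm} to $B$ cut at $j$, and to $B^T$ cut at $k$. This gives
\[
P_\pm=E_\pm\big[\Omega\otimes(1-K_\pm)\big]E_\pm^T .
\]
Next, apply \eqref{eq:Hmp} to the cut at $j$, and keep only the columns with index larger than $k$. By Lemma \ref{lem:rec}, $z^{(j)}$ restricts to $\theta_{j+1}\cdots\theta_kz^{(k)}$. Since $B^T$ is upper triangular, $B_{>j}^Tz^{(j)}$ restricts to $\theta_{j+1}\cdots\theta_kB_{>k}^Tz^{(k)}$. These are identities between rational functions, so they hold for complex $\e$. Therefore $Q=-E_-WE_+^T$.

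The determinant in Lemma \ref{lem:fermion}(ii) equals $\det P_-\det P_+\det(1+P_-^{-1}QP_+^{-1}Q^T)$. The lemma follows, because $\det P_-=m_j^2$, $\det P_+=m_k^2$ and $\Omega^{-1}=-\Omega$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ratio}}
In this proof, constants may also depend on $\tau$ and $N$. We have $\nu\asymp1/L$ and $r+t\asymp L$. As contour we take the boundary of the sector
\[\{\pi/8<\arg\e<7\pi/8,\ |\e|<\e_2\},
\]
where $\e_2\ge2$ is a large constant. It consists of two rays and an arc.

\medskip\noindent\textbf{Estimates for real $\e$:}
Since $D(i)=o(i)$, the error in Proposition \ref{prop:lin}(ii) tends to zero as $\kappa\to0$, uniformly in the column. Together with \eqref{eq:phibd}, this gives an $\e_1>0$ such that, for large $L$,
\begin{equation}\label{eq:blow}
b_i(\e)\ge c\qquad\text{for }j\le i\le k\text{ and }1/L\le\e\le\e_1 .
\end{equation}
Now let $\e=s/(\gamma L)$ with $s>0$ fixed, and put
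\[
\Phi(l)=\frac{s}{\tau+\sqrt{s^2+\tau^2}\,\coth(l\sqrt{s^2+\tau^2})}.
\]
By \eqref{eq:phi}, both $(a_j,b_j)$ and $(b_k,a_k)$ converge to $(\Phi(N),\Phi(N+\cos\psi))$. Moreover, $b_i=\varphi(n+k-i)+o(1)$ uniformly in $j\le i\le k$. So \eqref{eq:theta} gives
\[
\sum_{j<i\le k}\log\theta_i=-\sum_{j<i\le k}\big(\delta d_i+\e q_i\,\varphi(n+k-i)\big)+o(1).
\]
The function $\varphi$ is monotone and bounded. By summation by parts, replacing $d_i$ and $q_i$ by their means costs $O(D(r)/L)=o(1)$. Hence
\begin{equation}\label{eq:Thetalim}
\Theta\Big(\frac s{\gamma L}\Big)\to\frac{\exp\big(-\tau\cos\psi-s\int_0^{\cos\psi}\Phi(N+l)\,dl\big)}{1+\Phi(N)\Phi(N+\cos\psi)} .
\end{equation}

\medskip\noindent\textbf{Estimates on the contour:}
We claim that, on the whole contour,
\begin{equation}\label{eq:contour}
|\chi(\e)^t\Theta(\e)|\le Ce^{-cL|\e|},\qquad|g_\e^\pm|\le\frac{C}{|\e|+1/L}.
\end{equation}

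Let $0\le\arg\e\le\pi/4$. For $\lambda>0$, the numbers $1+\e^2$, $\e^2$ and $\e^2/(\lambda^2+\e^2)$ have arguments in $[0,2\arg\e]$. Project the denominator of \eqref{eq:theta} on the direction of $1+\e^2$, using the integral representation of $b_i\in\cS$. This shows that its modulus is at least
\[
|1+\e^2|+c\cos(2\arg\e)\,\big(|\e|^2+|\e|\,b_i(|\e|)\big).
\]
The arguments of $a_j(\e)$ and $b_j(\e)$ lie in $[-\arg\e,\arg\e]$, so $|1+a_jb_j|\ge1$. The function $\Theta$ is even and has real coefficients. Therefore
\begin{equation}\label{eq:Thetabd}
|\Theta(\e)|\le1\qquad\text{for }|\arg\e|\le\pi/4 .
\end{equation}
On both rays we get the stronger bound $|\Theta|\le Ce^{-cr|\e|}$. For $|\e|\le1/L$ this holds because $r\le L$. For $1/L\le|\e|\le\e_1$ it follows from \eqref{eq:blow}, and for larger $|\e|$ it follows from the term $|\e|^2$ above.

For $|\e|\ge2$ we have $|a_j|,|b_i|\le C/|\e|$, because all singular values are less than one. Hence $\theta_i=e^{-\eta_i}x_i^2+O(|\e|^{-2})$. If $\e_2$ is large enough, this gives $|\Theta|\le Ce^{-cr}$ on the arc. On the whole contour $\operatorname{Im}\e\ge c|\e|$, so $|\chi(\e)|\le e^{-c|\e|}$. This proves the first bound in \eqref{eq:contour}.

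For the second bound, note that for $l\le l'$ the $(l',l)$ entry of $(X-Y)^{-1}$ is
\[
x_{l'}^{-1}\prod_{l\le i<l'}\frac{y_i}{x_i}\le Ce^{-c\delta(l'-l)},
\]
by (A) and \eqref{eq:taylor}. So \eqref{eq:B} gives $\|\Lambda_\pm^{-1}\|\le C\min(n,1/\delta)\le CL$. For $\e>0$, Proposition \ref{prop:lin}(i) then yields
\[
|g_\e^-|^2\le\frac{a_j(\e)}\e\sup_{\lambda\ge c/L}\frac\lambda{\lambda^2+\e^2}\le\frac C{(\e+1/L)^2},
\]
and likewise for $g^+$. On the contour, $|\lambda^2+\e^2|\ge c(\lambda^2+|\e|^2)$ for all $\lambda\in[0,1]$. This completes the proof of \eqref{eq:contour}.

\medskip\noindent\textbf{Passage to the limit:}
Set $\e=s/(\gamma L)$ and $\hat g_s^\pm=g_\e^\pm/(\gamma L)$. As functions of $s$, the pairs $(a_j,b_j)$ and $(b_k,a_k)$ still belong to $\cS$. They have vectors $\hat g^\pm$, the same matrices $K_\pm$, and kernels $\hat H_\pm=H_\pm/(\gamma L)^2$.

For $A=\diag(1,\gamma L)$ and for $A=\diag(\gamma L,1)$, we have $A\Omega A=\gamma L\,\Omega$. It follows that $\cZ$ is similar to the matrix $\hat\cZ$ obtained by replacing $W$ with
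\[
\hat W=\oint\left[\binom1{-s}\otimes\hat g^-_s\right]\left[\binom{s}{-1}\otimes\hat g^+_s\right]^T\Xi(s)\,ds,\qquad\Xi(s)=\frac1\pi\,\chi(\e)^t\,\Theta(\e).
\]
By \eqref{eq:contour}, $|\hat g^\pm_s|\le C/(1+|s|)$ and $|\Xi(s)|\le Ce^{-c|s|}$. Thus $\|\hat W\|_1\le C$, and Lemma \ref{lem:K} gives $\|\hat\cZ\|_1\le C$.

For $l\ge1$, with $s_{l+1}=s_1$,
\[
\Tr\hat\cZ^l=\oint\!\cdots\!\oint\prod_{i=1}^l(s_i'-s_i)\hat H_+(s_i,s_i')\,(s_i'-s_{i+1})\hat H_-(s_i',s_{i+1})\,\Xi(s_i)\Xi(s_i')\,ds_i\,ds_i' .
\]
The integrand is bounded by $C^l\exp(-c\sum_i(|s_i|+|s_i'|))$, so the arc contributes $o(1)$. On the rays, each factor converges pointwise:
\begin{itemize}
\item $\chi(\e)^t\to e^{\ii s\sin\psi}$, since $2t/(\gamma L)\to\sin\psi$;
\item $\Theta(\e)$ converges by \eqref{eq:Thetalim}, \eqref{eq:Thetabd}, Vitali's theorem and evenness;
\item $\hat H_\pm$ converges by Lemma \ref{lem:cont}.
\end{itemize}
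All these limits depend only on $(\tau,N,\psi)$. By dominated convergence, the same is true of the limit of $\Tr\hat\cZ^l$.

Finally, $\det(1+\hat\cZ)=\sum_l\Tr\wedge^l\hat\cZ$. The $l$th term is a fixed polynomial in $\Tr\hat\cZ,\dots,\Tr\hat\cZ^l$, and it is bounded by $\|\hat\cZ\|_1^l/l!$. Hence the determinant converges to a limit depending only on $(\tau,N,\psi)$. The ratio in the proposition is nonnegative, so Lemma \ref{lem:det} completes the proof.\qed

\appendix
\section{Technical lemmas}
\subsection{Proof of Lemma \ref{lem:fermion}}
Describe a row of the strip by the variables $\sigma_{i-1}\sigma_i$, $i\in I$. We keep $\sigma_{j_-}=1$, and for now we allow both values of $\sigma_{j_+}$. Let $\mathsf X_i,\mathsf Y_i,\mathsf Z_i$ be the Pauli matrices, with $\mathsf Z_i=\sigma_{i-1}\sigma_i$. Then $\mathsf X_i\mathsf X_{i+1}$ flips $\sigma_i$. Up to a constant factor, the transfer matrix is $\cT=\cT_1^{1/2}\cT_2\cT_1^{1/2}$, where
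\[
\cT_1=\exp\sum_{i\in I}\beta J_i\mathsf Z_i,\qquad\cT_2=\exp\sum_{j_-<i<j_+}\operatorname{artanh}(y_i)\,\mathsf X_i\mathsf X_{i+1}.
\]
We normalize $\cT$ to have top eigenvalue one, and we let $\Psi$ be a unit top eigenvector.

The operators $\mathsf c_i=(\prod_{l<i}\mathsf Z_l)\mathsf X_i$ and $\mathsf c_i'=(\prod_{l<i}\mathsf Z_l)\mathsf Y_i$ anticommute and square to one. They satisfy $\mathsf Z_i=-\ii\mathsf c_i\mathsf c_i'$ and $\mathsf X_i\mathsf X_{i+1}=\ii\mathsf c_{i+1}\mathsf c_i'$. Write $\mathsf c(f,h)=\sum f_l\mathsf c_l+\ii\sum h_l\mathsf c_l'$. For a real matrix $A$, conjugation by $\exp(-\frac\ii2\sum A_{kl}\mathsf c_k\mathsf c_l')$ acts on $(f,h)$ through the symmetric matrix
\[
\exp\begin{pmatrix}0&A\\A^T&0\end{pmatrix}.
\]
Conjugation by $\cT$ therefore acts through $\cN\cN^T$, where $\cN$ is the product of the matrices for $\cT_1^{1/2}$ and $\cT_2^{1/2}$, in that order.

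The first of these matrices has diagonal blocks $\rho^{-1}$ and off-diagonal blocks $\rho^{-1}X$. The second has right block column $(-Y\Pi,\Pi)$, for a positive diagonal matrix $\Pi$. Thus
\[
\cN_{12}=\rho^{-1}(X-Y)\Pi,\qquad\cN_{22}=\rho^{-1}(1-XY)\Pi,\qquad\cN_{12}\cN_{22}^{-1}=B .
\]
With $\Sigma=\diag(1,-1)$, we have $\cN\Sigma\cN^T=\cN^T\Sigma\cN=\Sigma$. It follows that $1-B^TB=(\cN_{22}\cN_{22}^T)^{-1}$. Since $B$ is invertible, its singular values lie in $(0,1)$. It also follows that
\[
\cN\cN^T=\Sigma+2\binom B1(1-B^TB)^{-1}\binom B1^T .
\]

Let $f,h$ be real unit singular vectors, with $Bh=\lambda f$ and $B^Tf=\lambda h$. The last formula shows that $(f,\pm h)$ is an eigenvector of $\cN\cN^T$ with eigenvalue $\big(\frac{1+\lambda}{1-\lambda}\big)^{\pm1}$. Since $\Psi$ is a top eigenvector, $\mathsf c(f,h)\Psi=0$. As $(f,h)$ runs over a singular value decomposition, these relations identify $\Psi$ as the vacuum of a complete set of fermionic modes. So $\Psi$ is unique up to a phase, and Wick's theorem applies.

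The vector $\mathsf c(f,-h)\Psi$ is an eigenvector of $\cT$ with eigenvalue $\frac{1-\lambda}{1+\lambda}=\chi(\ii\lambda)$. Let $\mathsf a,\mathsf b$ range over the pair $(\sum f_l\mathsf c_l,\ \sum h_l\mathsf c_l')$. The correlations $(\Psi,\mathsf a\,\cT^t\mathsf b\,\Psi)$ then form the matrix
\[
\chi(\ii\lambda)^t\begin{pmatrix}1&\ii\\-\ii&1\end{pmatrix}=\frac1{\pi\ii}\oint\chi(\e)^t\begin{pmatrix}\e&\lambda\\-\lambda&\e\end{pmatrix}^{-1}d\e ,
\]
and correlations between different modes vanish. Summing over the modes, the correlations of the operators $(\mathsf c_l),(\mathsf c_l')$ at time separation $t$ form the matrix $\frac1{\pi\ii}\oint\chi^t\cH^{-1}d\e$. At $t=0$ this says that
\[
(\Psi,-\ii\mathsf c_k\mathsf c_l'\Psi)=U_{kl},\qquad(\Psi,\mathsf c_k\mathsf c_l\Psi)=(\Psi,\mathsf c_k'\mathsf c_l'\Psi)=\mathbf 1_{k=l}.
\]
By Wick's theorem, the expectation of $\prod_{i\in E}\mathsf Z_i$ is $\det U_{EE}$ for every $E\subset I$.

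Taking $E=I$ and using $\det U=1$, we see that $\Psi$ lies in the sector $\sigma_{j_+}=1$. On this sector $\cT$ has positive entries, so $\av{\cdot}_S$ is computed from $\Psi$. In this sector we also have $\sigma_j=\prod_{i\le j}\mathsf Z_i$ and $\sigma_k=\prod_{i>k}\mathsf Z_i$. This proves (i). Finally, Wick's theorem expresses $(\Psi,\sigma_j\cT^t\sigma_k\Psi)$, up to sign, as the Pfaffian of the antisymmetric matrix in (ii). Squaring proves (ii).\qed

\subsection{Proof of Lemma \ref{lem:cont}}
Let $C_0$ be the uniform bound. The measure $\mu$ of $a$ satisfies $\mu([0,s])\le2s\,a(s)\le2C_0s$. So every subsequence has a further subsequence along which $\mu$ converges vaguely on $[0,\infty)$. By the same bound, the integrals of continuous functions that are $O(\lambda^{-2})$ converge along it. The limiting measure is therefore determined by the limit of $a$, through uniqueness of the Stieltjes transform. Consequently
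\[
\mathcal G(\e,\e'):=\e\e'\,g_\e^Tg_{\e'}=\int\frac{\e\e'\lambda\,\mu(d\lambda)}{(\lambda^2+\e^2)(\lambda^2+\e'^2)}
\]
converges pointwise along the full sequence.

If $\operatorname{Re}\e^2\ge0$, then $|\lambda^2+\e^2|\ge(\lambda^2+|\e|^2)/\sqrt2$. For $|\e|\le|\e'|$, we deduce that
\[
|\mathcal G(\e,\e')|\le2|\e||\e'|^{-1/2}\int\frac{\mu(d\lambda)}{(\lambda^2+|\e|^2)^{3/4}}\le C\,|\e/\e'|^{1/2},
\]
where $C$ depends only on $C_0$. By \eqref{eq:K}, for $l\ge1$,
\[
\e\e'\,g_\e^TK^lg_{\e'}=\int_{(0,\infty)^l}\mathcal G(\e,s_1)\,\mathcal G(s_1,s_2)\cdots\mathcal G(s_l,\e')\prod_{i=1}^l\frac{2\,b(s_i)}{\pi(1+a(s_i)b(s_i))}\frac{ds_i}{s_i}.
\]
In the variables $\log s_i$, the bound on $\mathcal G$ decays exponentially away from the diagonal. Each of these integrals therefore converges, by dominated convergence. By Lemma \ref{lem:K}, the series $H(\e,\e')=\sum_{l\ge0}g_\e^TK^lg_{\e'}$ converges geometrically, uniformly along the sequence. The lemma follows.\qed

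\subsection{Proof of Corollary \ref{cor:ex}}
For (i), take $V_j=-\limsup_{n\to\infty}\sum_{j<i\le n}\ell_i(\beta_c)$. Then $(J_j,J_j',V_j)$ is stationary and ergodic, and Birkhoff's theorem gives (B). Theorem \ref{thm:one}(i) applies.

In each case of (ii), the mean of $\ell_j(\beta)$ increases continuously from $-\infty$ to $\infty$. We let $\beta_c$ be its zero. Normalizing $V$ changes $D$ only by a bounded factor, so we may ignore the normalization.

\medskip\noindent\textbf{Case (a):}
Let $\mathsf M_{ba}$ be the number of letters $b$ in the image of the letter $a$, and let $\lambda_0>1$ be the leading eigenvalue of $\mathsf M$. Choose $\varrho\in(1/\lambda_0,1)$ larger than the moduli of the other eigenvalues.

The fixed point is tiled by the $k$-fold images of its letters, which we call blocks of level $k$. These tilings are nested, and the origin is an endpoint at every level. An interval of length $n$ is a disjoint union of blocks, with at most $C$ blocks of each level $k$ and with $\lambda_0^k\le Cn$. If both ends of the interval are endpoints of level $k_0$, only levels $k\ge k_0$ are needed.

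View $\ell(\beta_c)$ as a row vector indexed by letters. It annihilates the frequency vector, which is the leading right eigenvector of $\mathsf M$. Its sum over a block of level $k$ is an entry of $\ell(\beta_c)\mathsf M^k$, and hence is $O(\varrho^k)$. Taking $V_0=0$, we conclude that $V$ is bounded, and that $V=O(\varrho^k)$ at all endpoints of level $k$.

Let $f\in\{p,q,d\}$. Let $S_k(a)$ be the sum of $f$ over a block of level $k$ and type $a$, computed as if $V$ vanished at the left end of the block. The true sum over such a block is $S_k(a)+O((\varrho\lambda_0)^k)$. Therefore
\[
S_{k+1}=S_k\mathsf M+O((\varrho\lambda_0)^k).
\]
We have $\mathsf M^k=\lambda_0^k\mathsf P+O(1)$, where $\mathsf P$ is the leading spectral projection. Iterating gives $S_k=\lambda_0^kS_\infty+O((\varrho\lambda_0)^k)$, where $S_\infty$ is a leading left eigenvector. The row vector of block lengths is $\lambda_0^k\mathbf 1\mathsf P+O(1)$, and $S_\infty=\bar f\,\mathbf 1\mathsf P$ for some number $\bar f$. So the sum of $f-\bar f$ over any block of level $k$ is $O((\varrho\lambda_0)^k)$. Summing over levels gives
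\[
D(n)=O\big(n^{1+\log\varrho/\log\lambda_0}\big).
\]

\medskip\noindent\textbf{Case (b):}
Let $w_j=\lfloor s_0+(j+1)\alpha\rfloor-\lfloor s_0+j\alpha\rfloor$ be the $j$th letter. The version with ceilings is treated in the same way. The number $\ell_j(\beta_c)$ is a fixed multiple of
\[
w_j-\alpha=\{s_0+j\alpha\}-\{s_0+(j+1)\alpha\}.
\]
So (A) holds, and $p_j,q_j,d_j$ are functions of bounded variation evaluated at $s_0+j\alpha$ modulo one. For Diophantine $\alpha$, the inequalities of Koksma and of Erd\H os--Tur\'an \cite[Chapter 2]{KN} give $D(n)=O(n^{1-c})$.

\medskip\noindent\textbf{Case (c):}
For Diophantine $\alpha$, Fourier series show that every smooth function of mean zero on the torus has the form $h(s)-h(s-\alpha)$ with $h$ smooth. Applied to $\ell(\beta_c)$, this gives (A), with $V_j$ a smooth function of $s_0+j\alpha$. Applied to $p-\bar p$, $q-\bar q$ and $d-\bar d$, it then gives $D(n)=O(1)$.\qed

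\end{document}
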